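# Stein fillings of cosphere bundles in non-positive curvature are homotopy equivalent to the base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Stein filling of the cosphere bundle of a closed non-positively curved manifold of dimension at least three is homotopy equivalent to that manifold. When the Euler characteristic vanishes, the filling is diffeomorphic to the cotangent disc bundle. We start by lifting a Lefschetz fibration to the universal cover of the filling, where the thimbles generate the Fukaya category with finite propagation. We then drag the boundary of a thimble far away, and show that the resulting Lagrangian splits into two summands, of which the one left behind must vanish. This forces the cover to be contractible.

## 1. Introduction

The cosphere bundle $S^*N$ of a closed manifold bounds the Stein domain $D^*N$. A basic problem in the study of fillings is to decide whether it bounds any other. We solve the homotopical form of this problem for the following class of manifolds.

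**Theorem 1.1.** *Let $N$ be a closed connected manifold of dimension $n\geq 3$ whose universal cover is diffeomorphic to $\mathbb R^n$. If $W$ is a Weinstein domain with contact boundary $S^*N$, then the projection $S^*N\to N$ extends to a homotopy equivalence $W\to N$.*

Stein domains are Weinstein, and the Cartan–Hadamard theorem supplies the hypothesis on $N$ in non-positive curvature. Nothing is assumed about the fundamental group or the Chern classes of $W$.

For $N=T^2$, fillings were classified by Wendl [Wen]. For surfaces of higher genus, Li, Mak and Yasui [LMY] computed the homology of exact fillings, and Sivek and Van Horn-Morris [SV] proved that Stein fillings are $s$-cobordant to the standard one. In higher dimensions, uniqueness up to diffeomorphism is known for tori and some related manifolds, by Bowden, Gironella and Moreno [BGM] and Geiges, Kwon and Zehmisch [GKZ], and for certain spheres, by Kwon and Oba [KO].

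These higher-dimensional results allow more general fillings than ours. They rely, however, on holomorphic curves passing through every point of the filling, which one does not expect when the base is negatively curved. To our knowledge, the homotopy type of Stein fillings was not known for any hyperbolic manifold of dimension at least three.

**Corollary 1.2.** *If $N$ is closed, non-positively curved and of dimension $n\geq3$, every Weinstein filling of $S^*N$ is diffeomorphic to a disc bundle over $N$. If $\chi(N)=0$, in particular if $n$ is odd, it is diffeomorphic to $D^*N$.*

*Proof.* We use the usual $s$-cobordism argument, as in [BGZ]. By Haefliger's theorem [Hae], a homotopy equivalence $N\to W$ is homotopic to an embedding in the interior. Let $W_0$ be a closed tubular neighbourhood of the image, and $C$ the closure of its complement.

Since the codimension is at least $3$, both boundary components of $C$ have the same fundamental group as $C$ and $W$. Excision in the universal cover shows that $\partial W_0\subset C$ is a homotopy equivalence, and Poincaré duality gives the same for $\partial W\subset C$. The Whitehead group of $\pi_1(N)$ vanishes by Farrell and Jones [FJ]. As $\dim C\geq6$, the cobordism $C$ is a product.

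If $\chi(N)=0$, take as the embedding a section of $S^*N$, pushed into a collar of $\partial W$. It is a homotopy equivalence by Theorem 1.1. Its normal bundle is the sum of a trivial line and the tangent bundle along the fibres of $S^*N$, which is $T^*N$. ∎

For example, if $N$ is a closed oriented hyperbolic $3$-manifold, every Stein filling of $S^*N$ is diffeomorphic to $N\times D^3$.

Write $\pi=\pi_1(N)$, which is also the fundamental group of $W$, and let $\tilde W$ be the universal cover. The symplectic content of the paper is the following statement.

**Theorem 1.3.** *Under the hypotheses of Theorem 1.1, the group $H_n(\tilde W;\mathbb F_2)=H_n(W;\mathbb F_2[\pi])$ vanishes.*

**Remark 1.4.** Smooth topology does not suffice here. The connected sum $D^*N\,\#\,(S^n\times S^n)$ has boundary $S^*N$ and is built from handles of index at most $n$.

**Remark 1.5.** We do not treat Liouville fillings that are not Weinstein, or aspherical manifolds not covered by $\mathbb R^n$. When $\chi(N)\neq0$, we do not identify the disc bundle in Corollary 1.2.

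The method is borrowed from Abouzaid's proof that nearby Lagrangians of vanishing Maslov class are homotopy equivalent to the zero section [Abo]. There, the group ring is admitted as a local system, Floer theory is carried to the universal cover, where it has finite propagation, and a generation theorem turns this into information about homotopy type. Group ring coefficients have also been applied to fillings by Shahul [Sha], through vanishing theorems for symplectic homology.

We apply Abouzaid's idea to the filling itself. A nonzero class in $H_n(\tilde W;\mathbb F_2)$ has odd intersection with some lifted Lefschetz thimble $D$. Since $\partial\tilde W=S^*\mathbb R^n$, we may drag the boundary of $D$ to a distant place. The resulting Lagrangian $D^g$ has a long tail, but the tail can be rerouted around any other thimble it meets. Floer theory therefore sees $D^g$ only near the two ends of the tail.

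Generation with finite propagation (Proposition 4.3) then splits $D^g$ into two summands. The one left behind does not interact with the boundary, and so vanishes by a version of Ganatra's non-properness theorem [Gan] (Lemma 2.2). This contradicts the odd intersection number.

Section 2 collects the Floer theory we need, and Section 3 deduces Theorem 1.1 from Theorem 1.3. The latter is proved in Sections 4 and 5.

### Notation and conventions

Homology and Floer theory have coefficients in $\mathbb F_2$ unless otherwise indicated. A *Lagrangian* in a Weinstein domain $X$ is a graded exact Lagrangian in the completion $\hat X$ which is cylindrical outside a compact set. We write $\partial L\subset\partial X$ for its Legendrian at infinity. Isotopies are through such Lagrangians, and are called positive or negative when the isotopy of boundaries is.

## 2. The Fukaya category of a Lefschetz fibration

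### 2.1. Stops

Let $X$ be a Weinstein domain of dimension $2n$, with a trivialisation of the square of its canonical bundle. We use the following facts from the work of Ganatra, Pardon and Shende ([GPS1, §3] and [GPS2, §2]).

**(F1)** If $\partial K\cap\partial L=\emptyset$, the Floer cohomology $HF^*(K,L)$ is defined. It is invariant under isotopies during which the boundaries remain disjoint, and it vanishes if $K\cap L=\emptyset$. Its dimension is finite and has the parity of the intersection number $K\cdot L$. If $L'$ is a small positive pushoff of $L$, then $HF^*(L,L')\cong H^*(L,\partial L)$.

**(F2)** A closed subset $\mathfrak f\subset\partial X$, called a stop, determines a partially wrapped Fukaya category. Its objects are the Lagrangians whose boundaries avoid $\mathfrak f$, and an isotopy through such objects induces an isomorphism. There are maps $HF^*(K,L)\to \operatorname{Hom}^*(K,L)$, compatible with composition and with removing the stop. A positive isotopy from $L$ to $L'$ defines a continuation class in $HF^0(L',L)$, which is invertible when the stop is empty.

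**(F3)** Call an isotopy $L^t$, $t\in[0,\infty)$, starting at $L$ a *wrapping* if $\partial L^t$ avoids $\mathfrak f$ and eventually leaves every compact subset of $\partial X\setminus\mathfrak f$. Suppose that $\partial L^s\cap\partial K=\emptyset$ for all $s\geq t$. Then
$$\operatorname{Hom}^*(L,K)=HF^*(L^t,K)\quad\text{or}\quad \operatorname{Hom}^*(K,L)=HF^*(K,L^t),$$
according to whether the wrapping is positive or negative.

### 2.2. Thimbles

An abstract Weinstein Lefschetz fibration consists of a Weinstein domain $(F,\lambda)$ of dimension $2n-2$ and a list of parametrised exact Lagrangian spheres $V_1,\dots,V_m\subset F$. Its total space $X$ is obtained from $F\times D^2$, with corners rounded, by attaching Weinstein $n$-handles along Legendrian lifts of the $V_j$ to $F\times S^1$. These lifts are placed near successive nonzero values of the angular coordinate $\theta$. Giroux and Pardon proved that every Weinstein domain is deformation equivalent to such a total space [GP, Theorem 1.10].

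The *thimble* $\Delta_j$ is the completed cocore of the $j$th handle. After shrinking $F$ by its Liouville flow and rescaling $\theta$, the boundary $\partial X$ contains a region
$$U=F\times(-\epsilon,\epsilon),\qquad\text{with contact form }\lambda+d\theta,$$
which is disjoint from every $\partial\Delta_j$. We take as our stop $\mathfrak f=\operatorname{core}(F)\times\{0\}$.

Let $\mathcal T$ be the homotopy category of twisted complexes over the Fukaya category with this stop. Let $\mathcal W$ be the corresponding category with no stop, and $q\colon\mathcal T\to\mathcal W$ the natural functor. Unadorned morphism groups are taken in $\mathcal T$.

**(F4)** The thimbles generate $\mathcal T$ [GPS2, Corollary 1.17]. They form an exceptional collection: $\operatorname{Hom}^*(\Delta_j,\Delta_j)=\mathbb F_2$, and $\operatorname{Hom}^*(\Delta_i,\Delta_j)=0$ for $i>j$.

**(F5)** The functor $q$ is the quotient by the *linking discs* of $\mathfrak f$ [GPS2, Theorem 1.20]. These are Lagrangian planes, each of which may be taken to lie in the cylindrical end over an arbitrarily small neighbourhood of a point of $\mathfrak f$. In particular, if $\operatorname{Hom}^*(I,S)=0$ for all linking discs $S$, then
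$$q\colon \operatorname{Hom}^*(I,M)\to\operatorname{Hom}^*_{\mathcal W}(I,M)$$
is an isomorphism for every $M\in\mathcal T$.

Up to homotopy, $X$ is obtained from $U$ by attaching one $n$-cell dual to each thimble. Taking intersection numbers with the thimbles therefore gives an isomorphism
$$H_n(X,U)\cong\bigoplus_{\text{thimbles}}\mathbb F_2. \tag{2.1}$$
Since $F$ has the homotopy type of an $(n-1)$-complex, $H_n(X)$ injects into this group. Both statements hold in any covering space.

The next lemma is standard, and is proved in Appendix A. Let $Z$ denote the Liouville vector field of $F$.

**Lemma 2.1.** *Each thimble has a positive wrapping and a negative wrapping. For large $t$, their boundaries lie in $F\times(-\epsilon,0)$ and $F\times(0,\epsilon)$ respectively, and move by the flow of $-\theta\,\partial_\theta-Z$.*

### 2.3. Summands of a plane

Ganatra proved that a non-compact connected exact Lagrangian has no nonzero proper summand in the wrapped Fukaya category [Gan]. The form of this principle that we need has a short direct proof.

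**Lemma 2.2.** *Let $L\cong\mathbb R^n$ be a Lagrangian with a positive wrapping whose boundary eventually stays in $F\times(-\epsilon/2,0)$. Let $I$ be a direct summand of $L$ in $\mathcal T$ such that $\operatorname{Hom}^*(I,S)=0$ for all linking discs $S$. Then $I=0$.*

*Proof.* Replacing $L$ by an isomorphic object, we may assume that $\partial L^t\subset F\times(-\epsilon/2,0)$ for all $t\geq0$. Let $L^\sharp$ be obtained from $L$ by applying the Reeb flow at infinity for time $\epsilon/2$, and $L^\flat$ by applying it for a very short time. The boundary of $L^\sharp$ lies in $F\times(0,\epsilon/2)$, so (F3) gives
$$\operatorname{Hom}^0(L,L^\sharp)=HF^0(L,L^\sharp).$$

Composition with the continuation class in $HF^0(L^\sharp,L^\flat)$ sends this group to $HF^0(L,L^\flat)=H^0(D^n,\partial D^n)=0$. Since that class is invertible in $\mathcal W$, we conclude that
$$q\colon\operatorname{Hom}^0(L,L^\sharp)\to\operatorname{Hom}^0_{\mathcal W}(L,L^\sharp)\quad\text{vanishes.}\tag{2.2}$$

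Choose $i\colon I\to L$ and $r\colon L\to I$ with $ri=\mathrm{id}$, and an isomorphism $u\colon L\to L^\sharp$ in $\mathcal W$. By (F5), $u\circ q(i)=q(y)$ for some $y\in\operatorname{Hom}^0(I,L^\sharp)$. Then (2.2) gives $u\circ q(ir)=q(yr)=0$. Hence $q(ir)=0$, and so $q(\mathrm{id}_I)=q(riri)=0$. Applying (F5) again gives $\mathrm{id}_I=0$. ∎

## 3. Reduction to the middle dimension

From now on, $N$ and $W$ are as in Theorem 1.1, and $Y=S^*N$. The manifold $W$ is obtained from a collar on $Y$ by attaching handles of index at least $n\geq3$. This has three consequences:

* the maps $\pi_1(W)\leftarrow\pi_1(Y)\to\pi$ are isomorphisms;
* since $N$ is aspherical, the projection extends to a smooth map $p\colon W\to N$;
* restriction $H^2(W;\mathbb Z)\to H^2(Y;\mathbb Z)$ is injective, so that $2c_1(W)=0$.

We fix a trivialisation of the square of the canonical bundle of $W$ and pull it back to $\tilde W$. The map $p$ lifts to a proper equivariant map $\tilde p\colon\tilde W\to\tilde N$, and
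$$\partial\tilde W=S^*\tilde N\cong\mathbb R^n\times S^{n-1}.$$

*Proof of Theorem 1.1, assuming Theorem 1.3.* The space $\tilde W$ is homotopy equivalent to an $n$-complex, and its integral homology below degree $n$ is a quotient of that of its boundary. Its reduced homology therefore vanishes outside degrees $n-1$ and $n$, and $H_{n-1}(\tilde W;\mathbb Z)$ is generated by a fibre $S^*_x\tilde N$.

If $x$ is a regular value of $\tilde p$, this fibre bounds the compact oriented manifold $\tilde p^{-1}(x)$. Thus $H_{n-1}(\tilde W;\mathbb Z)=0$.

The group $H_n(\tilde W;\mathbb Z)$ is free abelian, being the top homology of a complex. Its reduction modulo $2$ injects into $H_n(\tilde W;\mathbb F_2)$, so it vanishes by Theorem 1.3. Hence $\tilde W$ is contractible. Since $p$ induces an isomorphism on fundamental groups, it is a homotopy equivalence. ∎

## 4. Floer theory in the universal cover

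After a deformation, which does not change the contact boundary, we may assume that $W$ is the total space of a fibration $(F;V_1,\dots,V_m)$ and that $F$ is a Weinstein handlebody.

The Lagrangian that we construct in Section 5 need not project to an embedded Lagrangian in $W$, so it is not an object of the category that [Abo] attaches to a cover. We work instead in a large compact piece of $\tilde W$, to which Section 2 applies.

### 4.1. Truncating the cover

Let $\tilde F\to F$ be the cover induced by $\tilde W$. Call a finite set of handles of $\tilde F$ *closed* if it contains all the handles to which its members are attached. The union of a closed set of handles is a Weinstein domain which is preserved by the backward Liouville flow. Every compact subset of $\tilde F$ lies in such a union. It follows that the Legendrian isotopies of Lemma 2.1 lift to isotopies in $S^*\tilde N$ with relatively compact traces.

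Choose one lift of each thimble, and continue to denote it by $\Delta_j$. The other lifts are then $\gamma\Delta_j$, for $\gamma\in\pi$. We extend $\tilde p$ to be constant along the rays of the cylindrical end, and say that a set *lies over* $A\subset\tilde N$ if its image is contained in $A$.

As $\tilde N\cong\mathbb R^n$, we can choose a smooth closed ball $B\subset\tilde N$ with two properties:

* each $\Delta_j$, and the closures of the traces of the two lifted isotopies of $\partial\Delta_j$, lie over the interior of $B$;
* the interiors of the translates of $B$ cover $\tilde N$.

Let $d$ be the word metric on $\pi$ for the finite generating set $\{\gamma:\gamma B\cap B\neq\emptyset\}$. Thus
$$d(\gamma,\gamma')>1\iff\gamma B\cap\gamma'B=\emptyset.$$

**Lemma 4.1.** *For every compact $\Omega\subset\tilde N$ there is a Weinstein domain $X\subset\tilde W$ with the following properties.*

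1. *It is the total space of a Lefschetz fibration whose thimbles are finitely many of the $\gamma\Delta_j$.*
2. *Over a neighbourhood of $\Omega$, the domain $X$, its boundary, its Liouville form and its region $U$ agree with those lifted from $W$.*
3. *Its thimbles generate $\mathcal T$ and have endomorphism algebra $\mathbb F_2$. Moreover $\operatorname{Hom}^*(\gamma\Delta_i,\gamma'\Delta_j)=0$ if $i>j$, or if $i=j$ and $\gamma\neq\gamma'$.*

*Proof.* The cover $\tilde W$ is obtained from $\tilde F\times D^2$ by attaching handles along Legendrian lifts of all the spheres $\gamma V_j$. This construction is local on the fibre. The corner is rounded using a Liouville collar of $\partial\tilde F$, and each handle is attached within a neighbourhood of $\gamma V_j\times S^1$.

Select the finitely many handles which meet the preimage of a compact neighbourhood $\Omega'$ of $\Omega$. Then choose the union $F'$ of a closed set of handles of $\tilde F$. Take it so large that the omitted handles, and the collars they affect, are far from the selected spheres and from the part of $\tilde F\times D^2$ lying over $\Omega'$. Performing the same construction with $F'$ and the selected spheres gives a domain $X$ satisfying (1) and (2).

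For fixed $j$, the spheres $\gamma V_j$ are pairwise disjoint. The corresponding handles can therefore be slid to distinct angles, in any order, without crossing the stop. Applying (F4) to these orderings gives (3). ∎

We restrict $\tilde p$ to $X$ and extend it to $\hat X$, constant along rays. Each thimble $\gamma\Delta_j$ of $X$ still lies over $\gamma B$. We call $\gamma\in\pi$ *central* if $\gamma B\subset\Omega$.

### 4.2. Finite propagation

**Lemma 4.2.** *Let $L$ be a Lagrangian in $X$ with $\partial L=\gamma\,\partial\Delta_j$, where $\gamma$ is central. Then $L$ has positive and negative wrappings which modify it only over $\gamma B$, and whose boundaries behave as in Lemma 2.1.*

*If $L$ lies over $A$, and $K$ is an object lying over the complement of $A\cup\gamma B$, then*
$$\operatorname{Hom}^*(K,L)=\operatorname{Hom}^*(L,K)=0.$$

*Proof.* The lifted Legendrian isotopies of Lemma 2.1 lie over the interior of $\gamma B$, hence in $\partial X$. They avoid the stop of $X$. Eventually they move in $U$ by the flow of $-\theta\partial_\theta-Z$, so they converge to that stop.

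Extend them to isotopies of $L$ by Hamiltonians supported in the cylindrical end, over $\gamma B$. All the wrapped Lagrangians lie over $A\cup\gamma B$, and so are disjoint from $K$. The vanishing follows from (F1) and (F3). ∎

In particular,
$$\operatorname{Hom}^*(\gamma\Delta_i,\gamma'\Delta_j)=0\quad\text{if }d(\gamma,\gamma')>1\text{ and at least one of }\gamma,\gamma'\text{ is central.}\tag{4.1}$$

Define the *support* of an object $M\in\mathcal T$ to be the set of $\gamma$ such that $\operatorname{Hom}^*(\gamma\Delta_j,M)\neq0$ for some thimble $\gamma\Delta_j$ of $X$. The next result says that generation is local. What matters is that its constant is the number $m$ of thimbles of $W$, which does not depend on $X$.

**Proposition 4.3.** *Suppose that the support of $M$ is contained in $A\subset\pi$, and that every element at distance less than $m$ from $A$ is central. Then $M$ lies in the triangulated subcategory generated by the thimbles $\gamma\Delta_j$ with $d(\gamma,A)<m$.*

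*Proof.* All morphism spaces in $\mathcal T$ are finite dimensional, by Lemma 2.1, (F3) and (F4). We mutate $M$ through the thimbles, treating all lifts of one thimble at once. Set $M_m=M$, and define successively
$$M_{i-1}=\operatorname{Cone}\Big(\bigoplus_\gamma\operatorname{Hom}^*(\gamma\Delta_i,M_i)\otimes\gamma\Delta_i\longrightarrow M_i\Big),\qquad i=m,\dots,1.$$

By Lemma 4.1(3) and descending induction, $\operatorname{Hom}^*(\gamma\Delta_j,M_{i-1})=0$ for all $j\geq i$. Since the thimbles generate, $M_0=0$. Thus $M$ is an iterated cone of the thimbles appearing in these direct sums.

Suppose that the support of $M_i$ lies within distance $m-i$ of $A$, as it does for $i=m$. The thimbles used to form $M_{i-1}$ are then indexed by central elements within that distance of $A$. By (4.1), the support of $M_{i-1}$ lies within distance $m-i+1$ of $A$. The result follows by induction. ∎

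## 5. Moving a thimble

Fix one of the chosen lifts $D=\Delta_{j_0}$, and an element $g\in\pi$ which preserves the orientation of $\tilde N$ and satisfies
$$d(1,g)>2m+2.\tag{5.1}$$
Such elements exist at arbitrarily large distance, because $\pi$ is infinite. The main result of this section is the following.

**Proposition 5.1.** *For all sufficiently large $\Omega$, the domain $X$ contains a Lagrangian $D^g$, isotopic to $D$ and with boundary $g\,\partial D$, such that*
$$\operatorname{Hom}^*(h\Delta_i,D^g)=0$$
*for every thimble $h\Delta_i$ of $X$ with $d(h,g)>m+1$.*

The isotopy is allowed to cross the stop. We first explain how the proposition implies the vanishing of middle homology.

*Proof of Theorem 1.3.* Suppose that $a\in H_n(\tilde W)$ is nonzero. By (2.1), it has odd intersection with some lifted thimble. After translating $a$, we may assume that $a\cdot D=1$ for one of the chosen lifts $D$.

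Since $a$ is represented by a compact cycle, there is an $r\geq0$ such that $a\cdot\gamma\Delta_j=0$ whenever $d(1,\gamma)>r$. Choose an orientation-preserving $g$ with $d(1,g)>r+2m+2$. Take $\Omega$ so large that Proposition 5.1 applies, that the cycle lies over $\Omega$, and that every $\gamma$ with $d(1,\gamma)\leq r+m$ is central.

For a thimble $K=\gamma\Delta_i$ with $\gamma$ central, let $K^+$ be a stage of its positive wrapping after which the boundary remains in $U$. It defines a class in $H_n(X,U)$. If $L$ is any Lagrangian with boundary disjoint from $U$, then (F1) and (F3) give
$$K^+\cdot L\equiv\dim\operatorname{Hom}^*(K,L)\pmod 2.\tag{5.2}$$

By Lemma 4.1(3) and (4.1), the coordinates of $[K^+]$ under (2.1) are as follows. The coordinate at $K$ is $1$. Every other nonzero coordinate is at a thimble $\gamma'\Delta_j$ with $j>i$ and $d(\gamma,\gamma')\leq1$.

We can therefore clear the coordinates of $a$ by subtracting such classes, first for $i=1$, then for $i=2$, and so on. Each step enlarges the set of indices involved by a distance of at most one. We obtain
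$$a=\sum_\nu\,[K_\nu^+]\in H_n(X,U),\qquad K_\nu=\gamma_\nu\Delta_{i_\nu},\quad d(1,\gamma_\nu)\leq r+m.$$

Each $\gamma_\nu$ has distance greater than $m+1$ from $g$. Proposition 5.1 and (5.2) now give $a\cdot D^g=0$. But $D^g$ is isotopic to $D$, so they define the same class in $H_n(X,\partial X)$, and $a\cdot D^g=a\cdot D=1$. This is a contradiction. ∎

### 5.1. Construction of the Lagrangian

Since $g$ preserves orientation, there is a path of embeddings $\iota_t\colon B\to\tilde N$ from the inclusion to $g|_B$. The Legendrian $\partial D$ lies over the interior of $B$. The cotangent lifts of the $\iota_t$ therefore carry it through a Legendrian isotopy in $S^*\tilde N$, ending at $g\,\partial D$. This is where we use the contact structure on $\partial W$.

**Lemma 5.2.** *If $d(h,1)>1$ and $d(h,g)>1$, the path $\iota_t$ is homotopic, relative to its endpoints, to a path of embeddings whose images avoid $hB$.*

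*Proof.* The open set $O=\tilde N\setminus hB$ is connected, and contains $B$ and $gB$. For any open $O'\subset\tilde N$, taking the derivative at the centre of $B$ gives a weak homotopy equivalence from $\operatorname{Emb}(B,O')$ to the frame bundle of $O'$. It thus suffices to prove the corresponding statement for a path of frames.

The underlying path in $\tilde N$ is homotopic, relative to its endpoints, to a path in $O$, because $O$ is connected and $\tilde N$ is simply connected. This homotopy lifts to the frame bundle, keeping the end frames fixed. ∎

Only finitely many translates $hB$ meet the trace of $\iota_t$. For each of these to which Lemma 5.2 applies, fix such a homotopy. We require the interior of $\Omega$ to contain:

* the trace of $\iota_t$, and the traces of these finitely many homotopies;
* every $\gamma B$ with $d(\gamma,\{1,g\})\leq m+1$.

The Legendrian isotopy then takes place in $\partial X$. Extend it to a Hamiltonian isotopy of $\hat X$, supported in the cylindrical end over a small neighbourhood of the trace. We define $D^g$ to be the image of $D$. It is an embedded Lagrangian plane with boundary $g\,\partial D$, and hence an object of $\mathcal T$.

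**Lemma 5.3.** *The support of $D^g$ lies within distance $1$ of $\{1,g\}$.*

*Proof.* Let $d(h,\{1,g\})>1$. If $hB$ misses the trace of $\iota_t$, then $D^g$ lies over the complement of $hB$, provided the neighbourhood in the construction is small enough. Lemma 4.2 gives $\operatorname{Hom}^*(h\Delta_i,D^g)=0$.

Otherwise, apply the construction of $D^g$ to each path in the chosen homotopy, with Hamiltonians depending smoothly on the parameter. This gives an isotopy from $D^g$ to a Lagrangian $D'$ lying over the complement of $hB$. Throughout the isotopy, the boundary equals $g\,\partial D$. By (F2), $D^g\cong D'$ in $\mathcal T$, and Lemma 4.2 applies to $D'$. ∎

### 5.2. The summand left behind

*Proof of Proposition 5.1.* For $x\in\{1,g\}$, let $\mathcal T_x\subset\mathcal T$ be the triangulated subcategory generated by the thimbles $\gamma\Delta_j$ with $d(\gamma,x)\leq m$. By Lemma 5.3 and Proposition 4.3, $D^g$ lies in the subcategory generated by $\mathcal T_1$ and $\mathcal T_g$. By (4.1) and (5.1), there are no nonzero morphisms between these two subcategories in either direction. Therefore
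$$D^g\cong I\oplus J,\qquad I\in\mathcal T_1,\quad J\in\mathcal T_g.$$

We claim that $\operatorname{Hom}^*(I,S)=0$ for every linking disc $S$. Taking $S$ small, we may assume that it lies in the cylindrical end, over some translate $hB$. There are two cases.

Suppose first that $d(h,1)>m+1$. By Lemma 4.2, there are no nonzero morphisms from the generators of $\mathcal T_1$ to $S$, and the claim follows.

Suppose instead that $d(h,1)\leq m+1$. Then $hB\cap gB=\emptyset$ by (5.1). By (F3) and Lemma 4.2,
$$\operatorname{Hom}^*(D^g,S)=HF^*(L,S),$$
where $L$ is a stage of a positive wrapping of $D^g$ and $\partial L$ lies over $gB$. Outside a compact set, $L$ is the cylinder on $\partial L$. The Liouville flow pushes $S$ out of this compact set, while fixing its boundary and keeping it over $hB$. It therefore makes $S$ disjoint from $L$, and $HF^*(L,S)=0$ by (F1). Since $I$ is a summand of $D^g$, this proves the claim.

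By Lemma 4.2, the plane $D^g$ has a wrapping of the kind required in Lemma 2.2. That lemma gives $I=0$. Hence $D^g\in\mathcal T_g$, and the proposition follows from (4.1). ∎

## Appendix A. Wrapping in an open book

We prove Lemma 2.1. The boundary of the total space of a Lefschetz fibration is the contact open book with page $F$ and monodromy the product of the Dehn twists in the $V_j$; see [GP] and [vK]. It therefore carries a contact form $\alpha$, with Reeb field $R$, and an angular coordinate $\theta\in\mathbb R/\ell\mathbb Z$ defined away from the binding, with the following properties.

* We have $\alpha=\lambda+d\theta$ on $U$, and $d\theta(R)$ is bounded below by a positive constant.
* The form $\alpha$ restricts to a Liouville form on each open page. We write $Z$ for its Liouville field.
* For $\theta$ near $0$, the page is the union of $F$ and a collar. On these collars, and near the binding, $R$ preserves the collar coordinate and $Z$ points towards the binding.

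The boundaries of the thimbles avoid the closed page $P$ at angle $0$.

On the complement of $P$, regard $\theta$ as taking values in $(0,\ell)$. The contact vector field of a Hamiltonian $H(\theta)$ is
$$X_H=H\,R+H'\,d\theta(R)\,Z.$$
Indeed, $\alpha(Z)=0$ gives $\alpha(X_H)=H$. The identity $d\alpha(X_H,\cdot)=dH(R)\,\alpha-dH$ is checked separately on $R$ and on vectors tangent to a page.

Take $H=\ell-\theta$ for the positive wrapping and $H=-\theta$ for the negative one. In both cases $H'=-1$, so $X_H$ points away from the binding. Moreover $d\theta(X_H)=H\,d\theta(R)$. The forward flow is therefore defined for all time on the complement of $P$, and $\theta$ tends monotonically to $\ell$ in the first case and to $0$ in the second, uniformly on compact sets.

Once $\theta$ is close to its limit, the term involving $Z$ carries any compact set through the collar and into $U$. In the coordinates of $U$, both vector fields equal $-\theta\partial_\theta-Z$, whose flow contracts compact sets to $\mathfrak f$ without meeting it. Applying these flows to $\partial\Delta_j$, and extending to isotopies of $\Delta_j$, proves the lemma. ∎
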